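\documentclass[11pt]{amsart}
\usepackage{amsmath,amssymb,amsthm}

\newtheorem{theorem}{Theorem}
\renewcommand{\thetheorem}{\Alph{theorem}}
\newtheorem{lem}{Lemma}[section]
\newtheorem{prop}[lem]{Proposition}
\numberwithin{equation}{section}

\newcommand{\bbT}{\mathbb{T}}
\newcommand{\bbR}{\mathbb{R}}
\newcommand{\bbZ}{\mathbb{Z}}
\newcommand{\eps}{\varepsilon}
\newcommand{\cC}{\mathcal{C}}
\newcommand{\cD}{\mathcal{D}}
\DeclareMathOperator{\inte}{int}
\DeclareMathOperator{\supp}{supp}
\DeclareMathOperator{\sgn}{sgn}
\DeclareMathOperator{\SL}{SL}

\title{Absolute partial hyperbolicity without coherence on tori}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We construct, on every torus of dimension at least five, an open set of absolutely partially hyperbolic diffeomorphisms which are isotopic to an Anosov automorphism and admit no centre foliation. Their unstable foliations have leaves which are bounded in the universal cover. Thus neither conclusion of the theorem of Brin, Burago and Ivanov on $\bbT^3$ holds in these dimensions.

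\medskip
\noindent\textbf{Keywords:} Partial hyperbolicity, Dynamical coherence, Quasi-isometric foliations.

\noindent\textbf{MSC 2020:} 37D30, 37C05, 57R30.
\end{abstract}

\maketitle

\section{Introduction}

Much of the classification of partially hyperbolic systems rests on the large-scale geometry of their invariant foliations. On the 3-torus, a uniform gap between the rates of expansion is enough to control this geometry and to produce a centre foliation. On tori of higher dimension, the same control has had to be taken as a hypothesis. In this paper, we show that from dimension five onwards it can fail, and that the centre foliation can fail to exist with it.

We first fix terminology. A diffeomorphism $f$ of a closed manifold $M$ is \emph{absolutely partially hyperbolic} if there are a continuous $Df$-invariant splitting into non-zero bundles
\[
TM=E^s\oplus E^c\oplus E^u,
\]
constants $0<\gamma_-<1<\gamma_+$ and an integer $n\geq1$ such that
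\[
\|Df^nv^s\|<\gamma_-^n<\|Df^nv^c\|<\gamma_+^n<\|Df^nv^u\|
\]
for all unit vectors $v^s\in E^s$, $v^c\in E^c$ and $v^u\in E^u$. If $\gamma_\pm$ are allowed to depend on the base point, then $f$ is \emph{pointwise} partially hyperbolic. Both conditions are $C^1$-open, and the bundles depend continuously on $f$.

The bundles $E^s$ and $E^u$ are tangent to the stable and unstable foliations. Here a foliation means a continuous foliation with $C^1$ leaves. We call $f$ \emph{dynamically coherent} if $E^{cs}=E^c\oplus E^s$ and $E^{cu}=E^c\oplus E^u$ are also tangent to invariant foliations. A foliation is \emph{quasi-isometric} if, on the universal cover, distance along a leaf is bounded by a fixed affine function of the ambient distance.

Brin proved that an absolutely partially hyperbolic diffeomorphism with quasi-isometric stable and unstable foliations is dynamically coherent \cite{Bri03}. Brin, Burago and Ivanov then proved that every absolutely partially hyperbolic diffeomorphism of $\bbT^3$ has quasi-isometric stable and unstable foliations, and so is coherent \cite{BBI09}. For $\bbT^d$ with $d>3$, quasi-isometry appears as an assumption in results on leaf conjugacy \cite{Ham13} and on ergodicity \cite[Section 5]{HU14}; see also \cite[Section 14]{HP18}. Fisher, Potrie and Sambarino obtained both quasi-isometry and coherence for maps joined to an Anosov automorphism by a path of partially hyperbolic diffeomorphisms \cite{FPS14}. To our knowledge, it has remained open whether absolute partial hyperbolicity alone gives either property on $\bbT^d$.

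The known incoherent examples do not decide this. Wilkinson observed that an automorphism of a six-dimensional nilmanifold from \cite{Sma67} has a non-integrable centre bundle \cite{Wil98}, and there are incoherent examples on unit tangent bundles of hyperbolic surfaces \cite{BGHP20}. These are absolutely partially hyperbolic, but the manifolds are not tori. The example of Rodriguez Hertz, Rodriguez Hertz and Ures on $\bbT^3$ is only pointwise partially hyperbolic \cite{RHRHU16}.

We show that both properties fail on an open set of maps. We begin with quasi-isometry.

\begin{theorem}\label{bounded}
Let $d\geq5$ and $C\in\SL(d-2,\bbZ)$. If $B\in\SL(2,\bbZ)$ has sufficiently large trace, then there is an absolutely partially hyperbolic $C^\infty$ diffeomorphism $f:\bbT^d\to\bbT^d$, isotopic to $B\times C$ and with $\dim E^s=\dim E^u=1$, such that every diffeomorphism $C^1$-close to $f$ has an unstable leaf whose lifts to $\bbR^d$ are bounded. In particular, its unstable foliation is not quasi-isometric.
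\end{theorem}

\begin{theorem}\label{incoherent}
The map $f$ in Theorem \ref{bounded} can be chosen so that no diffeomorphism $C^1$-close to $f$ admits a foliation tangent to $E^{cs}$ or a foliation tangent to $E^c$.
\end{theorem}

The foliations excluded by Theorem \ref{incoherent} are not required to be invariant. Taking $C$ hyperbolic gives examples isotopic to an Anosov automorphism for every $d\geq5$. In larger dimensions we can rule out integral manifolds even locally, where an \emph{integral manifold} of a bundle is a $C^1$ submanifold whose tangent spaces are the fibres of that bundle.

\begin{theorem}\label{noleaves}
If $d\geq18$, the map $f$ in Theorems \ref{bounded} and \ref{incoherent} can be chosen so that some non-empty open set meets no integral manifold of $E^{cs}$ or of $E^c$.
\end{theorem}

The examples are deformations of a product on $\bbT^2\times\bbT^{d-2}$. The unstable direction comes from the first factor on a repeller and from the second factor on an attractor, and a small shear joins the two. This way of exchanging bundles is due to \cite{RHRHU16} and was developed further by Hammerlindl; see \cite{Ham18} and the account in \cite[Section 3.1]{UY26}. In \cite{RHRHU16}, the same Anosov map supplies the strong direction on one invariant torus and the centre direction on another, which prevents an absolute gap. We use instead the attractor of a \emph{flow} supported in a ball. A flow can be run quickly near the attractor and slowly everywhere else, and this separates the rates.

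In Section \ref{secmodels} we describe the flows, and in Section \ref{secconstruction} we use them to define $f$. We establish absolute partial hyperbolicity and prove Theorem \ref{bounded} in Section \ref{secph}. Theorems \ref{incoherent} and \ref{noleaves} are proved in Section \ref{secincoherence}.

Our examples have centre dimension $d-2$ and are not transitive. They leave open the case of $\bbT^4$, as well as the cases of one-dimensional centre and of transitive maps.

\section{Attractors in a ball}\label{secmodels}

In this section we find the flows used in the construction. A \emph{model} in dimension $k$ consists of a compactly supported smooth flow $\varphi_t$ on $\bbR^k$, a non-empty compact set $N\subset\bbR^k$, a smooth nowhere vanishing 1-form $\theta$ defined near $N$, and constants $\lambda>\mu>1$ such that
\begin{itemize}
\item $\varphi_t(N)\subset\inte N$ for all $t>0$,
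\item $\varphi_t^*\theta=\lambda^t\theta$ on $N$ for all $t\geq0$, and
\item $\|D\varphi_1w\|\leq\mu\|w\|$ for all $w\in\ker\theta$ based in $N$.
\end{itemize}
In place of the last condition it suffices to have $\|D\varphi_t|_{\ker\theta}\|=O(\mu^t)$, since the constant can be absorbed by speeding up the flow. A model in dimension $k$ gives one in each larger dimension: take the product with a linear contraction of a closed ball, and cut off the vector field away from the new set $N$.

Let $X$ be the generator of a model flow. The function $\theta(X)$ is bounded on $N$ and satisfies $\theta(X)\circ\varphi_t=\lambda^t\theta(X)$. Hence
\begin{equation}\label{thetaX}
\theta(X)=0\quad\text{on }N.
\end{equation}

Our first model is the suspension of Smale's derived-from-Anosov map \cite{Sma67}. This flow is used in \cite{FW80}, and is viewed inside the 3-sphere in \cite{BW83}.

\begin{lem}\label{model3}
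There is a model in every dimension $k\geq3$.
\end{lem}
\begin{proof}
Let $B_0=\left(\begin{smallmatrix}2&1\\1&1\end{smallmatrix}\right)$, with leading eigenvalue $\lambda>2$. Take linear coordinates near $0\in\bbT^2$ in which $B_0(w,y)=(w/\lambda,\lambda y)$. Modify $B_0$ near $0$ by setting
\[
G(w,y)=\big(w/\lambda+\psi_1(y)\psi_2(w),\ \lambda y\big).
\]
Here $\psi_1$ and $\psi_2$ are smooth with small support, $0\leq\psi_1\leq1$, $\psi_1=1$ near $0$, $\psi_2(0)=0$, and $0<1/\lambda+\psi_2'\leq2$ with equality on the right at $0$. Then $G$ is a diffeomorphism of $\bbT^2$, isotopic to $B_0$ relative to $0$, and $0$ is a source. Moreover, $G^*dy=\lambda\,dy$ and $\|DG|_{\ker dy}\|\leq2$.

Let $\varphi_t$ be the suspension flow of $G$. If $\tau\in[0,1]$ is the suspension coordinate, then $\theta=\lambda^\tau dy$ is a smooth form on the mapping torus. It satisfies $\varphi_t^*\theta=\lambda^t\theta$ and $\|D\varphi_t|_{\ker\theta}\|=O(2^t)$. The orbit of $0$ is repelling, so it has a small open neighbourhood whose complement $N$ satisfies $\varphi_t(N)\subset\inte N$ for $t>0$.

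The complement of this orbit is the punctured torus bundle with monodromy $B_0$. This bundle is the complement of the figure-eight knot in $S^3$, and so is an open subset of $\bbR^3$. Cutting off the vector field away from $N$ gives a model in dimension three.
\end{proof}

The second model is needed only for Theorem \ref{noleaves}. As in \cite{Wil98}, its key feature is a bracket of two weak directions which is a strong direction.

\begin{lem}\label{model16}
In every dimension $k\geq16$, there is a model for which $\theta\wedge d\theta$ vanishes nowhere on $N$.
\end{lem}
\begin{proof}
Let $\Sigma=\Gamma\backslash\SL(3,\bbR)$, where $\Gamma$ is a cocompact lattice \cite{Bor63}. Consider the flow given by right multiplication by $\operatorname{diag}(e^{-t},1,e^t)$. It multiplies the left-invariant field $E_{13}$ by $e^{2t}$, and for $t\geq0$ it multiplies the remaining elements of the standard basis by at most $e^t$. Let $\theta_0$ be the left-invariant form which reads off the $(1,3)$ entry. Since $[E_{12},E_{23}]=E_{13}$, the form $\theta_0\wedge d\theta_0$ vanishes nowhere.

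Embed the 8-manifold $\Sigma$ in $\bbR^{16}$ and choose a metric connection on its normal bundle. Lift the flow to this bundle by parallel transport followed by multiplication by $e^{-t}$. Let $N$ be a thin closed disc bundle and $\theta$ the pullback of $\theta_0$. Then $\varphi_t^*\theta=e^{2t}\theta$. Inside $\ker\theta$, the tangent spaces to the fibres are invariant and contracted, while the quotient grows at most like $e^t$. Thus $\|D\varphi_t|_{\ker\theta}\|=O(e^{3t/2})$. Identify $N$ with a tubular neighbourhood and cut off as before.
\end{proof}

\section{The construction}\label{secconstruction}

Let $k=d-2$ and $M=\bbT^2\times\bbT^k$, and fix a model in dimension $k$. As $C$ preserves orientation, it is isotopic to a diffeomorphism which is the identity on a small ball in $\bbT^k$. Rescale the model so that both $N$ and the support of the flow lie in this ball. Composing with $\varphi_1$, we obtain a diffeomorphism $g$ of $\bbT^k$ which is isotopic to $C$ and equals $\varphi_1$ near $N$. Fix a smooth vector field $Y$ on $\bbT^k$ with $\theta(Y)=1$ on $N$. We also regard $X$, $Y$ and $\theta$ as objects on $M$.

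We choose constants in the following order. Take $L>\max\{\|Dg\|,\|Dg^{-1}\|\}$ and an integer $T\geq1$ with $\lambda^T>L$. Then take $\gamma_\pm$ with
\begin{equation}\label{gammas}
\max\{L,\mu^T\}<\gamma_+<\lambda^T,\qquad
\gamma_-^{-1}>\max\{2,L,\|D\varphi_{-T}\|\}.
\end{equation}
Finally, let $B\in\SL(2,\bbZ)$ be any matrix with an eigenvalue
\begin{equation}\label{Lambda}
\Lambda>\max\{2\gamma_+^2,\ \gamma_-^{-1}\}.
\end{equation}
Take linear coordinates near $0\in\bbT^2$ in which $B(x,s)=(\Lambda x,s/\Lambda)$, scaled so that the box $|x|\leq4\Lambda$, $|s|\leq3$ is embedded. The fields $\partial_x,\partial_s$ and the forms $dx,ds$ are defined on all of $\bbT^2$. We use the product metric on $M$ in which $\partial_x$ and $\partial_s$ are orthonormal.

The map $f$ is obtained from $B\times g$ by three modifications. The first creates two sinks in the $x$-direction. Let $a:\bbR\to\bbR$ be an odd smooth function such that
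\begin{itemize}
\item $a(x)=\Lambda x$ near $0$ and for $x\geq3$,
\item $a(1)=1$ and $a(2)=2$, with $a(x)>x$ on $(0,1)$ and $a(x)<x$ on $(1,2)$, and
\item $a'\geq\frac12$ everywhere, $a'(1)=\frac12$, and $a'\geq\Lambda$ on $[2,\infty)$.
\end{itemize}
Choose smooth functions $\rho$ on $\bbR$ and $\chi$ on $\bbT^k$ with values in $[0,1]$. We require that $\rho=1$ near $[-1,1]$ with $\supp\rho\subset(-2,2)$, and that $\chi=1$ near $N$ with $\supp\chi\subset g^{-1}(\inte N)$. Writing $\omega=\rho(s)\chi(z)$, define
\[
f_0(x,s,z)=\big((1-\omega)\Lambda x+\omega a(x),\ s/\Lambda,\ g(z)\big)
\]
for $|x|\leq3$ and $|s|\leq2$, and let $f_0=B\times g$ elsewhere. The first coordinate has positive $x$-derivative, so $f_0$ is a diffeomorphism. Scaling $\omega$ gives an isotopy to $B\times g$.

Consider the sets
\begin{align*}
V&=\{|x|\leq2,\ |s|\leq1\}\times N, & U&=V\cap\{0<|x|<2\},\\
Q&=\{\tfrac12\leq|x|\leq\tfrac32,\ |s|\leq\tfrac12\}\times\varphi_{1/2}(N), & P&=f_0^2(Q),
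\end{align*}
and
\[
A=\{|x|=1,\ s=0\}\times\bigcap_{t\geq0}\varphi_t(N).
\]
Near $V$ we have $f_0(x,s,z)=(a(x),s/\Lambda,\varphi_1(z))$. Thus $Q\subset\inte U$, $f_0(Q)\subset\inte Q$ and $A\subset\inte P$. The compact set $\Delta=Q\setminus\inte f_0(Q)$ is disjoint from $P$.

The second modification is a shear. Let $\beta\geq0$ be a smooth function which is even in $x$, compactly supported in $\inte U$, positive on $\Delta$ and zero near $P$. If $(s,z)$ lies in the projection of $P$, then $(\frac32,s,z)\in\Delta$. After multiplying $\beta$ by a positive function of $(s,z)$, we may therefore assume that $\int_1^2\beta\,dx=1$ for $(s,z)$ near this projection. Let $\chi_1$ be a smooth function supported in $\inte N$ and equal to $1$ near $\varphi_{1/2}(N)$. Define
\[
\sigma(x,s,z)=-\chi_1(z)+\int_{|x|}^2\beta(\xi,s,z)\,d\xi
\]
on $V$, and $\sigma=-\chi_1(z)$ elsewhere. This is a smooth function on $M$ which vanishes near $P$ and satisfies
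\begin{equation}\label{dsigma}
\partial_x\sigma=-\sgn(x)\beta.
\end{equation}
Let $S_\eps$ be the time-$\eps$ map of the vector field $\sigma Y$. It fixes the $\bbT^2$-coordinate, preserves $\bbT^2\times N$, and is the identity near $P$.

The third modification speeds up the flow near $A$. Let $\kappa:M\to[0,1]$ be smooth, supported in $\inte P$ and equal to $1$ near $A$. Let $H$ be the time-$(T-1)$ map of $\kappa X$. Define
\[
f_\eps=f_0\circ S_\eps,\qquad f=f_\eps\circ H.
\]
Then $f$ is a smooth diffeomorphism isotopic to $B\times C$, and $f^*ds=\Lambda^{-1}ds$ on all of $M$. The constant $\eps>0$ will be decreased finitely many times, with all other choices held fixed.

The set $V$ is forward invariant under $f$, and there $f$ acts on $(x,s)$ by $(a(x),s/\Lambda)$. On $P$, the last coordinate of $f$ is $\varphi_\tau(z)$ for a smooth function $\tau\geq1$ which equals $T$ near $A$. Using \eqref{thetaX}, we obtain
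\begin{equation}\label{onP}
f(P)\subset\inte P,\qquad \bigcap_{n\geq0}f^n(P)=A,\qquad f^*\theta=\lambda^\tau\theta\ \text{ on }P.
\end{equation}

Fix $0<\delta<\frac12$ such that $a(x)=\Lambda x$ near $[-\delta,\delta]$ and $\supp\beta\subset\{\delta<|x|<2-\delta\}$. Define
\[
Z=V\cap\{\delta/(2\Lambda)\leq|x|\leq2-\delta\}.
\]
This compact set is forward invariant, contains $Q$ and $\supp\beta$, and is entered by every orbit starting in $U$. Choose $m$ with $f_0^m(Z)\subset\inte P$. For small $\eps$ we also have $f_\eps^m(Z)\subset\inte P$, and we define a 1-form on $Z$ by
\[
\Theta=(f_\eps^m)^*\theta.
\]
The maps $f$ and $f_\eps$ agree outside $P$. Both send $P$ into its interior and multiply $\theta$ there by a positive function. It follows that $f^m(Z)\subset P$, and that
\begin{equation}\label{multiple}
(f^n)^*\theta\text{ is a positive multiple of }\Theta\text{ on }Z\text{ for all }n\geq m.
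\end{equation}
When $\eps=0$, the form $\Theta=\lambda^m\theta$ vanishes on $\partial_x$. The purpose of the shear is to change this.

\begin{lem}\label{shear}
If $\eps>0$ is small, then $\sgn(x)\,\Theta(\partial_x)<0$ on $Z\setminus f(Q)$.
\end{lem}
\begin{proof}
For $p=(x,s,z)\in Z$, write $p_i=f_\eps^i(p)$ and $Df_\eps^i\partial_x=u_i\partial_x+w_i$, where $w_i$ is tangent to $\bbT^k$. Then $u_i=(a^i)'(x)\geq2^{-i}$ and $w_0=0$. The last coordinate of $S_\eps$ is $z+\eps\sigma Y+O(\eps^2)$ in the $C^1$ norm. By induction on $i\leq m$, we have $w_i=O(\eps)$ and
\[
\theta(w_{i+1})=\lambda\theta(w_i)+\lambda\eps u_i\,\partial_x\sigma(p_i)+O(\eps^2),
\]
uniformly in $p$. By \eqref{dsigma},
\begin{equation}\label{firstorder}
\sgn(x)\,\Theta(\partial_x)=-\eps\sum_{i=0}^{m-1}\lambda^{m-i}u_i\,\beta(p_i)+O(\eps^2).
\end{equation}

Let $b=\frac12\min_\Delta\beta>0$. The set $Q\cap\{\beta\leq b\}$ is a compact subset of $\inte f_0(Q)$, so for small $\eps$ it lies in $f_\eps(Q)=f(Q)$. Suppose that $p\notin f(Q)$, and let $i\leq m$ be the first time with $p_i\in Q$. Then $p_i\notin f_\eps(Q)$, and so $\beta(p_i)>b$. As $\beta$ vanishes on $P$, we have $i<m$. All terms of the sum in \eqref{firstorder} are non-negative, so the sum is at least $2^{-m}b$. The claim follows for small $\eps$.
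\end{proof}

\section{Partial hyperbolicity}\label{secph}

In this section we prove Theorem \ref{bounded}. Let
\[
K=M\setminus\bigcup_{n\geq0}f^{-n}(\inte P).
\]
This is a compact invariant set disjoint from $U$. By \eqref{onP}, each orbit outside $K\cup A$ tends to $A$ in the future and to $K$ in the past. We will find the splitting on these two sets and then extend it.

For $\gamma>0$, say that a compact invariant set has a \emph{$\gamma$-splitting of index $i$} if over this set there is a continuous invariant splitting $TM=E^-\oplus E^+$ with $\dim E^+=i$, such that $\gamma^{-n}Df^n$ tends to zero uniformly exponentially on $E^-$ as $n\to\infty$ and on $E^+$ as $n\to-\infty$. We use two standard facts. The growth rates of a block triangular cocycle lie between the extreme rates of its diagonal blocks. Also, if the rates on a continuous invariant subbundle and on its quotient lie on opposite sides of $\gamma$, then summing a geometric series gives an invariant complement, and hence a $\gamma$-splitting.

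\begin{lem}\label{pieces}
For small $\eps$, each of $K$ and $A$ has a $\gamma_+$-splitting of index one, and a $\gamma_-$-splitting with $E^+=\ker ds$. Moreover, $Df$ preserves the direction of $\partial_x$ at every point outside $Z$, and $\|Df^2\partial_x\|\geq\Lambda/2$ on $K$.
\end{lem}
\begin{proof}
Near $A$, we have $f(x,s,z)=(a(x),s/\Lambda,\varphi_T(z))$. On $A$, the hyperplane field $\ker\theta$ is therefore invariant and is expanded by at most $\mu^T$, while its quotient is multiplied by $\lambda^T$. The restriction of $Df^{-1}$ to $\ker ds$ has norm less than $\gamma_-^{-1}$, while $TM/\ker ds$ is multiplied by $\Lambda^{-1}$. By \eqref{gammas} and \eqref{Lambda}, this gives both splittings on $A$.

The flow of $\sigma Y$ preserves $Z$, and outside $Z$ both $\partial_x\sigma$ and $\kappa$ vanish. So at a point $p\notin Z$,
\[
Df\,\partial_x=J(p)\,\partial_x,\qquad J=(1-\omega)\Lambda+\omega a'(x),
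\]
where $J=\Lambda$ off the box $|x|\leq3$, $|s|\leq2$. We always have $J\geq\frac12$, and $J(p)<\Lambda$ is possible only when $0<|x|<2$ and $\omega>0$. In that case $f(p)$ lies in the coordinate box and has $|s|<1$ and $z\in N$. If also $J(f(p))<\Lambda$, then $f(p)\in U$. Thus an orbit in $K$ never has $J<\Lambda$ twice in a row, and $\|Df^2\partial_x\|\geq\Lambda/2>\gamma_+^2$ on $K$.

Over $K$, the flag $\bbR\partial_x\subset\ker ds\subset TM$ is invariant. The action on the middle quotient is the $z$-derivative of the last coordinate of $f_\eps$. For small $\eps$, this map and its inverse have norm less than $L$. The action on the last quotient is multiplication by $\Lambda^{-1}$. Since $\Lambda^{-1}<\gamma_-<L^{-1}$ and $L<\gamma_+$, we obtain both splittings on $K$.
\end{proof}

To extend these splittings, we use an argument going back to Sacker and Sell \cite{SS74} and Ma\~n\'e \cite{Man77}. A similar criterion is used in \cite{Ham18}. Given $\gamma$, call a vector $v$ \emph{forward bounded} if $\gamma^{-n}\|Df^nv\|$ is bounded for $n\geq0$, and \emph{backward bounded} if it is bounded for $n\leq0$.

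\begin{lem}\label{extend}
Suppose that $K$ and $A$ have $\gamma$-splittings of index $i$. Suppose also that every other orbit contains a point $p$ with an $i$-dimensional subspace $E\subset T_pM$ whose non-zero vectors are backward bounded but not forward bounded. Then $M$ has a $\gamma$-splitting of index $i$, in which $E^-$ and $E^+$ consist of the forward and backward bounded vectors respectively.
\end{lem}
\begin{proof}
Define $E^-$ and $E^+$ as in the statement. Narrow cones around the given bundles on $A$ extend to a neighbourhood of $A$, where they remain invariant and expanded in the appropriate time directions. The usual cone argument then shows that $E^-$ has codimension $i$ along any orbit which tends to $A$. In the same way, $E^+$ has dimension $i$ along any orbit which tends to $K$ in the past. Hence $E^+(p)=E$, and $TM=E^-\oplus E^+$ at every point of $M$.

It remains to prove uniformity. Let $F=\gamma^{-1}Df$. No non-zero vector has a bounded $F$-orbit, so by compactness there is $q$ such that $\max_{|j|\leq q}\|F^jv\|\geq2\|v\|$ for all $v$. For $v\in E^-$, let $b_n=\sup_{j\geq n}\|F^jv\|$. Applying the last inequality to $F^jv$ for $j\geq n+q$ gives $b_{n+q}\leq b_n/2$. In particular, $b_0=\max_{0\leq j<q}\|F^jv\|$, which is at most a fixed multiple of $\|v\|$. So $F$ contracts $E^-$ uniformly exponentially. It follows that $E^-$ is closed in $TM$, and as its dimension is constant, it is continuous. The argument for $E^+$ is symmetric.
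\end{proof}

\begin{prop}\label{ph}
For small $\eps>0$, the map $f$ is absolutely partially hyperbolic with $\dim E^s=\dim E^u=1$. It has $E^{cu}=\ker ds$ on $M$ and $E^{cs}=\ker\Theta$ on $Z$.
\end{prop}
\begin{proof}
First take $\gamma=\gamma_-$. The bundle $\ker ds$ is continuous and invariant, and equals $E^+$ on both $K$ and $A$. By continuity, its estimates persist along orbits near these sets. So Lemma \ref{extend} applies with $E=\ker ds$, and we call the resulting splitting $E^s\oplus E^{cu}$.

Now take $\gamma=\gamma_+$. If $v$ is based in $Z$ and $\Theta(v)\neq0$, then by \eqref{onP} and \eqref{multiple}, the sequence $\theta(Df^nv)$ is eventually non-zero and geometric with ratio $\lambda^T>\gamma_+$. Thus $v$ is not forward bounded.

An orbit outside $K\cup A$ has a first point $p$ in $Z$, because $Z$ is compact and disjoint from $K$. Since $Q\subset Z$, we have $p\notin f(Q)$. By Lemma \ref{shear}, the vector $\partial_x$ at $p$ is not forward bounded. By Lemma \ref{pieces}, its backward iterates are multiples of $\partial_x$, and $\|Df^2\partial_x\|>\gamma_+^2$ near $K$. So it is backward bounded, and Lemma \ref{extend} gives a splitting $E^{cs}\oplus E^u$ of index one. We have seen that $E^{cs}\subset\ker\Theta$ on $Z$, and the dimensions agree.

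The description by bounded vectors shows that $E^s\subset E^{cs}$ and $E^u\subset E^{cu}$. Setting $E^c=E^{cs}\cap E^{cu}$ gives the required splitting with the constants $\gamma_\pm$.
\end{proof}

The failure of quasi-isometry now follows from the position of the attractor.

\begin{proof}[Proof of Theorem \ref{bounded}]
Apply the construction to a model from Lemma \ref{model3}. Condition \eqref{Lambda} holds whenever the trace of $B$ is large. If $\hat f$ is $C^1$-close to $f$, then it is absolutely partially hyperbolic and $\hat f(P)\subset\inte P$. Take $p\in\bigcap_{n\geq0}\hat f^n(P)$. Any point on the unstable leaf of $p$ is backward asymptotic to $p$, so its distant backward iterates lie in $P$, and hence so does the point itself.

The set $P$ lies in the product of an embedded box in $\bbT^2$ and a ball in $\bbT^k$. Every lift of the leaf is therefore bounded. As the leaf is a line of infinite length, the unstable foliation is not quasi-isometric.
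\end{proof}

\section{Incoherence}\label{secincoherence}

We keep the notation of the previous sections. The hypersurface $x=0$ separates the two halves of $U$, and Lemma \ref{shear} gives opposite signs on its two sides. We show that centre-stable curves from both sides run into it in the same direction and in finite time. This is the obstruction found in \cite{RHRHU16}, which appears for surface endomorphisms in \cite[Section 4]{HH21}. We argue with cones so that the proof applies to perturbations.

There is $c_0$ such that $\|D\varphi_1w\|\leq\mu\|w\|+c_0|\theta(w)|$ for all vectors $w$ based in $N$, as one sees by splitting $w$ along $Y$ and $\ker\theta$. Choose $R>\max_N\|Y\|$ with $\mu R+c_0<\lambda R$, and define a cone field on $N$ by
\[
\cD=\{w:\|w\|\leq R\,\theta(w)\}.
\]
It contains $Y$, and $D\varphi_1$ maps its non-zero vectors into its interior. Fix $1<\lambda_1<\lambda$.

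On $V\cap\{|x|\leq\delta\}$, the function $\sigma$ does not depend on $x$, and so
\begin{equation}\label{middle}
f(x,s,z)=(\Lambda x,\ s/\Lambda,\ h_s(z)).
\end{equation}
As $\eps\to0$, the map $(s,z)\mapsto h_s(z)$ tends to $\varphi_1(z)$ in $C^1$, and $\Theta$ tends to $\lambda^m\theta$. We make a final choice of $\eps$ so that
\begin{itemize}
\item $Dh_0w\in\inte\cD$ and $\theta(Dh_0w)>\lambda_1\theta(w)$ for all non-zero $w\in\cD$,
\item $\Theta(w)>0$ at every point of $Z$ for all non-zero $w\in\cD$, and
\item the map \eqref{middle} has $\|Df|_{\ker dx}\|<L$.
\end{itemize}

For $0<r<1$, let $W=\{|x|\leq\delta,\ |s|\leq r\}\times N$. Given $\hat f$ close to $f$, with centre-stable bundle $\hat E^{cs}$, define cones on $W$ by
\[
\cC=\{v\in\hat E^{cs}: v_z\in\cD,\ |ds(v)|\leq r\,\theta(v)\},
\]
where $v_z$ is the component of $v$ tangent to $\bbT^k$. Let $\Pi$ be the set of points whose forward $\hat f$-orbit stays in $W$.

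\begin{lem}\label{cones}
There are $r,c,c_1>0$ such that the following hold for all $\hat f$ sufficiently $C^1$-close to $f$, all $p=(x,s,z)\in W$ and all $v\in\cC(p)$.
\begin{enumerate}
\item The vector $\partial_x$ is transverse to $\hat E^{cs}(p)$, and $|dx(v)|\leq c_1\theta(v)$.
\item If $\hat f(p)\in W$, then $D\hat fv\in\cC$ and $\theta(D\hat fv)\geq\lambda_1\theta(v)$.
\item If $|x|\geq\delta/(2\Lambda)$, then $\sgn(x)\,dx(v)\geq c\,\theta(v)$.
\item The point $\hat f(p)=(x',s',z')$ has $|x'-\Lambda x|<\delta/2$, $|s'|<r$ and $z'\in\inte N$.
\item The set $\Pi$ contains no non-trivial segment parallel to $\partial_x$.
\end{enumerate}
\end{lem}
\begin{proof}
We first take $\hat f=f$. At points with $x=0$, the hyperplane $\ker dx$ is forward invariant and expanded by less than $L<\gamma_+$, so it equals $E^{cs}$. Any other point of $W$ has a forward iterate in $W\cap Z$, and up to that time the direction of $\partial_x$ is preserved. The set $W\cap Z$ is disjoint from $f(Q)$, so $\partial_x$ is transverse to $E^{cs}=\ker\Theta$ there by Lemma \ref{shear}. This gives transversality on $W$. In particular, $\theta$ is positive on the non-zero vectors of $\cC$, and (1) follows by compactness.

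Let $v\in\cC$ be non-zero. By \eqref{middle}, the $z$-component of $Dfv$ is $Dh_0v_z+O(r\theta(v))$. For small $r$, it lies in $\inte\cD$ and we have $\theta(Dfv)>\lambda_1\theta(v)$. Also $|ds(Dfv)|=\Lambda^{-1}|ds(v)|<r\,\theta(Dfv)$. This proves (2) with strict inequalities.

If $|x|\geq\delta/(2\Lambda)$, then $p\in Z$ and $\Theta(v)=0$. For small $r$ this gives
\[
\Theta(\partial_x)\,dx(v)=-\Theta(v_z)-\Theta(\partial_s)\,ds(v)<0.
\]
By Lemma \ref{shear}, $\sgn(x)\,dx(v)>0$, and (3) follows by compactness. Item (4) is immediate from \eqref{middle}.

Now fix $r$. The conditions above are strict inequalities on compact sets of points and unit vectors. Since $\hat E^{cs}$ depends continuously on $\hat f$, they hold with uniform constants on a neighbourhood of $f$.

Finally, as $L<\Lambda$, the cone $\{\|v-dx(v)\partial_x\|\leq|dx(v)|\}$ is strictly invariant under the derivative of \eqref{middle}, which multiplies $dx$ by $\Lambda>2$. For $\hat f$ close to $f$, it is still invariant and $|dx|$ is at least doubled on it. So the iterates of a segment parallel to $\partial_x$ cannot all lie in $W$. This proves (5).
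\end{proof}

By item (3), a curve tangent to $\cC$ moves towards the middle of $W$ when followed backward. Applying this to each of its iterates shows that it reaches $\Pi$.

\begin{lem}\label{merge}
For each $\ell>0$ there is $n_0$ with the following property. Let $\hat f$ be as in Lemma \ref{cones}, and let $\alpha:[0,\ell]\to W$ be a $C^1$ curve with $\alpha'\in\cC$ and $\theta(\alpha')=1$. If $\hat f^j(\alpha(\ell))\in W$ for $0\leq j\leq n_0$, then $\alpha(0)\in\Pi$.
\end{lem}
\begin{proof}
Let $I_n$ be the set of $t$ such that $\hat f^j(\alpha(t))\in W$ for $0\leq j\leq n$, and write $x_n(t)$ for the $x$-coordinate of $\hat f^n(\alpha(t))$. By item (4) of Lemma \ref{cones}, a point $t\in I_{n-1}$ lies in $I_n$ exactly when $|x_n(t)|\leq\delta$. By items (2) and (3),
\begin{equation}\label{monotone}
\frac{d}{dt}|x_n(t)|\geq c\lambda_1^n\quad\text{whenever }t\in I_n\text{ and }|x_n(t)|\geq\frac{\delta}{2\Lambda}.
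\end{equation}

We claim that $t_*\in I_n$ implies $[0,t_*]\subset I_n$. This is clear for $n=0$. Assume it for $n-1$, and suppose that $|x_n(t)|>\delta$ for some $t<t_*$. At the first later time where $|x_n|=\delta$, the derivative of $|x_n|$ is not positive. This contradicts \eqref{monotone}, and the claim follows.

Let $\ell_n=\delta/(c\lambda_1^n)$ and $t_*\in I_n$. If $t\leq t_*$ and $|x_n(t)|\geq\delta/(2\Lambda)$, then \eqref{monotone} applies on all of $[t,t_*]$, and so $t_*-t<\ell_n$. By item (4), every $t\in[0,t_*-\ell_n]$ therefore lies in $I_{n+1}$. Choose $n_0$ with $\sum_{n\geq n_0}\ell_n\leq\ell$. Since $\ell\in I_{n_0}$, induction shows that $0\in I_n$ for all $n$.
\end{proof}

A foliation cannot carry an open piece of a transversal into $\Pi$, and this gives our second result.

\begin{proof}[Proof of Theorem \ref{incoherent}]
Let $\zeta:[0,\ell]\to\inte N$ be an embedded integral curve of $Y$, with $\ell<\frac12$ and $c_1\ell<\delta/2$. Take $n_0$ from Lemma \ref{merge}. The forward $f$-orbit of $p_0=(0,0,\zeta(\ell))$ lies in $\inte W$. So if $\hat f$ is close enough to $f$, then $\hat f^j(p)\in W$ for $0\leq j\leq n_0$ and all $p$ near $p_0$.

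Suppose that there is a foliation tangent to $\hat E^{cs}$. By Lemma \ref{cones}, it is transverse to $\partial_x$ on $W$. For each $p=(x,0,\zeta(\ell))$ near $p_0$, we can therefore lift $\zeta$ to a curve
\[
\alpha_p(t)=(x_p(t),0,\zeta(t)),\qquad \alpha_p(\ell)=p,
\]
in the leaf through $p$. Its tangent lies in $\cC$ and has $\theta(\alpha_p')=1$. Thus $|x_p'|\leq c_1$, so the lift stays in $W$ and is defined on all of $[0,\ell]$. The map $p\mapsto\alpha_p(0)$ is a holonomy map of the foliation, and so is continuous and injective. Its image is a non-trivial segment parallel to $\partial_x$. By Lemma \ref{merge}, this segment lies in $\Pi$, which contradicts item (5) of Lemma \ref{cones}.

Now suppose that there is a foliation tangent to the centre bundle $\hat E^c$. On $W$, the bundle $E^c=E^{cs}\cap\ker ds$ is transverse to the planes spanned by $\partial_x$ and $\partial_s$. If $\hat f$ is close enough to $f$, the same is true of $\hat E^c$, and the lift of $Y$ to $\hat E^c$ lies in $\cC$. We lift $\zeta$ as before, this time through all points $p=(x,s,\zeta(\ell))$ near $p_0$. Along each lift $|dx|\leq c_1$ and $|ds|\leq r$, so the lift stays in $W$. By invariance of domain, the image of the holonomy map is open in the plane $z=\zeta(0)$. It lies in $\Pi$ by Lemma \ref{merge}, and we reach the same contradiction.
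\end{proof}

The arguments so far apply to any model. It remains to use the second one.

\begin{proof}[Proof of Theorem \ref{noleaves}]
Carry out the construction with a model from Lemma \ref{model16}. By \eqref{onP}, \eqref{multiple} and Proposition \ref{ph}, on the open set $\inte P$ we have
\[
E^{cs}=\ker\theta,\qquad E^c=\ker\theta\cap\ker ds.
\]
If $\theta$ vanishes on a $C^1$ submanifold, then so does $d\theta$, by Stokes' theorem. However, both bundles contain the kernel of $\theta$ in the tangent space of $\bbT^k$. The restriction of $d\theta$ to this kernel is nowhere zero, since $\theta\wedge d\theta\neq0$. Hence no integral manifold of either bundle meets $\inte P$.
\end{proof}

\end{document}
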